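\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Sp}{{\bf S}}
\newcommand{\Hy}{{\bf H}}
\newcommand{\E}{\widetilde{\bf Ein}}
\newcommand{\tM}{\widetilde M}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\tSL}{\widetilde{\SL}_2}

\begin{document}
\title[Essential flows on conformally flat Lorentzian manifolds]{Classification of closed conformally flat Lorentzian manifolds with an essential conformal flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A conformal flow on a semi-Riemannian manifold is \emph{essential} if it is not isometric for any smooth metric in the conformal class. By the theorem of Ferrand \cite{ferrand} and Obata \cite{obata}, the only closed Riemannian manifold with such a flow is the round sphere.

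In Lorentzian signature the problem has a local half and a global half. The local half is the Lorentzian Lichnerowicz Conjecture, which predicts that the manifold is conformally flat; see \cite{fm,mp,dfmpz} for the real-analytic case. The global half asks which closed, conformally flat Lorentzian manifolds carry an essential flow. C. Frances \cite{frances} used Schottky groups to construct infinitely many topological types in each dimension. R. Lee and K. Melnick, who set the classification as a goal, obtained it under a hypothesis on the holonomy:

\begin{theorem}[\cite{lm}]
A closed, conformally flat Lorentzian manifold of dimension $n\ge3$ with unipotent holonomy is essential exactly when it is finitely covered by $\Sp^1\times\Sp^{n-1}$.
\end{theorem}

This article solves the global half in dimensions $n\ge5$, with no assumption on the holonomy or on the developing map. Up to finite covers, the answer consists of the manifolds found by Frances and one further family.

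\begin{theorem}\label{main}
Let $M$ be a closed, connected, conformally flat Lorentzian manifold of dimension $n\ge5$ with an essential conformal flow. Then a finite cover of $M$ is diffeomorphic to one of the following:
\begin{enumerate}[(I)]
\item $\Sp^1\times\#_k(\Sp^1\times\Sp^{n-2})$ for some $k\ge0$, where $k=0$ means $\Sp^1\times\Sp^{n-1}$;
\item $\mathcal B\times\Sp^{n-3}$, where $\mathcal B$ is the quotient of $\tSL(\R)$ by a cocompact lattice.
\end{enumerate}
Conversely, each of these manifolds has a finite cover that carries a conformally flat Lorentzian structure with an essential flow.
\end{theorem}

We say that $M$ \emph{has type} I or II accordingly. In particular $M$ is never aspherical, and $\pi_1(M)$ is virtually a central extension of a free or surface group by $\Z$.

If the Lichnerowicz Conjecture holds, the words ``conformally flat'' can be deleted from the hypothesis. The following case is unconditional, because the main theorem of \cite{dfmpz} says that its hypotheses imply conformal flatness.

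\begin{corollary}
Let $M$ be a closed, connected, real-analytic Lorentzian manifold of dimension $n\ge5$. Suppose that some conformal vector field, near some point, is not Killing for any metric in the conformal class. Then $M$ has type I or II.
\end{corollary}

The proof leads to two kinds of examples which appear to be new. The first realizes type II. The second shows that the bound on $n$ is needed.

\begin{theorem}\label{examples}
\begin{enumerate}
\item For $n\ge5$ there are closed, conformally flat Lorentzian manifolds of type II with a nonsingular lightlike conformal flow that preserves a continuous metric in the conformal class, but no smooth one.
\item For any lattice $\Gamma<\mathrm{Sol}$, the aspherical $4$-manifold $(\Gamma\backslash\mathrm{Sol})\times\Sp^1$ has a conformally flat Lorentzian structure with an essential flow.
\end{enumerate}
\end{theorem}

The classification in dimensions $3$ and $4$ is not obtained here.

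Our proof is organized by the Jordan type of the flow. Semisimple flows are treated in Section \ref{sec.ss}, and timelike or spacelike translations in Section \ref{sec.transl}. Most of the work concerns lightlike translations, in Section \ref{sec.null}. There $M$ carries a codimension-one foliation whose leaves have transverse similarity structures. A divergence identity shows that the leaves develop injectively. An isoperimetric inequality then shows that each leaf of a compact minimal set with holonomy omits exactly one line. The examples are in Section \ref{sec.examples}.

\subsection{Sources of the methods}
The lightlike flow and its foliation are those used in \cite{lm}. Lemma \ref{convex} adapts the convexity argument of Carri\`ere \cite{carriere} and Klingler \cite{klingler}. The radius function $r$ comes from Fried \cite{fried}. Lemma \ref{iso} is a weighted form of Plante's construction of transverse measures \cite{plante}, and Lemma \ref{hardy} uses the self-improvement of Hardy inequalities, as in \cite{kz}. Proposition \ref{elliptic} is related to a theorem of Kamishima on Fefferman metrics \cite{kamishima}. The deformation in Theorem \ref{examples} (1) is analogous to Barbot's deformations of flag structures \cite{barbot}.

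\section{Preliminary definitions and reductions}

Throughout, $n\ge5$ and $m=n-2$.

\subsection{Developing maps and conformal flows}

Let $V=\R^{n,2}$. The space of null rays in $V$ is $\Sp^{n-1}\times\Sp^1$, and we write $\E$ for its universal cover. The identity component $G$ of the conformal group of $\E$ is an infinite cyclic cover of $\SO^0(n,2)$. For a subspace $W$, let $\E(W)$ be the set of points lying over rays in $W$. A positive function $\sigma$, homogeneous of degree one on an open part of the null cone, defines a metric in the conformal class by restriction to $\{\sigma=1\}$.

For $p$ null, the components of $\E\setminus\E(p^\perp)$ are \emph{patches}, conformal to Minkowski space. The boundary of a patch consists of three \emph{vertices} and two \emph{sheets}, each diffeomorphic to $\Sp^m\times\R$.

Let $M$ be closed and conformally flat, with $\Gamma=\pi_1(M)$, developing map $\delta:\tM\to\E$ and holonomy $h$. We pass to finite covers freely; by averaging, this does not affect essentiality. By Selberg's lemma we may assume that $h(\Gamma)$ is a torsion-free subgroup of $G$. A subset of $\E$ \emph{lifts} if $\delta$ has a continuous section over it.

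Conformal vector fields on $M$ correspond to elements $Y\in\mathfrak{so}(V)$ centralized by $h(\Gamma)$. The flow of $Y$, on $M$ or on $\tM$, is written $\varphi^t$. It is \emph{unbounded} if it is not relatively compact in $\operatorname{Conf}(M)$. Essential flows are unbounded. We use the following standard facts.

\begin{enumerate}[(F1)]
\item If a local diffeomorphism from a connected manifold maps some open subset diffeomorphically onto its target, then it is a diffeomorphism.
\item (Ehresmann--Thurston, see \cite{goldman}.) Any representation near $h$ is the holonomy of a structure on $M$ whose developing map is near $\delta$ on compact sets.
\item The flow of $Y$ is unbounded if and only if $h(\gamma_k)e^{t_kY}\to\infty$ in $G$ whenever $|t_k|\to\infty$ and both $z_k$ and $\gamma_k\varphi^{t_k}z_k$ stay in a compact subset of $\tM$. This expresses that $\operatorname{Conf}(M)$ acts properly on the Cartan bundle.
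\item Suppose a connected Lie group has exactly one noncompact simple factor $S$ in its Levi decomposition. If a discrete subgroup has Zariski dense image in $\operatorname{Ad}S$, then that image is discrete. This follows from Auslander's theorem \cite[8.24]{raghunathan}, and from the fact that commutators do not depend on lifts to a central extension.
\end{enumerate}

\subsection{Five kinds of flows}

\begin{proposition}\label{reduction}
Let $X$ generate an essential flow. After passing to a finite cover, $M$ has an unbounded flow whose generator $Y$ is of one of the following kinds.
\begin{enumerate}[(a)]
\item $Y$ is a complex structure on a subspace $W$ of signature $(2k,2)$, $k\ge1$, and vanishes on $W^\perp$. The image of $\delta$ meets $\E(W)$.
\item $Y$ is diagonalizable, with nonzero eigenvalues $\pm1$ of multiplicity two. The image of $\delta$ meets $\E(\operatorname{im}Y)$.
\item $Y$ is diagonalizable, with nonzero eigenvalues $\pm1$ of multiplicity one. Some point of the image of $\delta$ has null or zero component in $\ker Y$.
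\item $Y$ is a timelike or spacelike translation of the patches of a null vector $p$. The image of $\delta$ meets $\E(p^\perp)$.
\item $Y$ is a lightlike translation. If it has no zero in $M$, it commutes with $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
The function $\sigma(v)=\big(\sum_{i=0}^{n+1}\langle X^iv,X^iv\rangle^2\big)^{1/4}$ is invariant under $h(\Gamma)$ and $e^{tX}$. As $X$ is essential, $\sigma$ vanishes at some $v=\delta(z_0)$. Since $X$ is skew, the vectors $X^iv$ then span an isotropic subspace $I$.

By the Jordan decomposition, $X$ is a linear combination of elements of $\mathfrak{so}(V)$ that are polynomials in $X$ and are of three sorts: nilpotent; diagonalizable with eigenvalues in $\{0,\pm1\}$; or a complex structure on a subspace $W$, extended by zero. These elements preserve $I$ and define commuting flows on $M$. One of them, $Y$, must have unbounded flow.

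Suppose $Y$ is a complex structure on $W$. The components of $v$ in $W$ and $W^\perp$ lie in $I$, so they are null. If $W$ were definite, then $z_0$ would be fixed by a flow with $e^{tY}$ periodic, contrary to (F3). So $W^\perp$ is definite and (a) holds. If $Y$ is diagonalizable, the component of $v$ in $\ker Y$ is null for the same reason, and (b) or (c) holds.

If $Y$ is nilpotent, its nontrivial Jordan blocks have sizes $(2,2)$, $(3)$, $(3,3)$ or $(5)$. The first is case (e). The second is case (d), because $Yv$ is null only when $\langle p,v\rangle=0$. In the last two, let $\Delta$ be the isotropic plane $\operatorname{im}Y^2$ or $\operatorname{im}Y^3$, respectively. It contains every $Y$-invariant isotropic subspace, and the centralizer of $Y$ acts on it with determinant $\pm1$. So $h(\Gamma)$ virtually centralizes the lightlike translation spanning $\Lambda^2\Delta$. This field vanishes at $z_0$, hence has unbounded flow, and (e) holds.
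\end{proof}

\subsection{Regions of constant curvature}

We consider two situations in which $h(\Gamma)$ preserves a function $\sigma$.
\begin{itemize}
\item It preserves a subspace $V_0$ of signature $(2,2)$ or $(n-1,1)$, and $\sigma^2=|\langle y,y\rangle|$, where $y$ is the component in $V_0$.
\item It fixes a null vector $p$ up to sign, and $\sigma=|\langle p,\cdot\rangle|$.
\end{itemize}
The components of $\{\sigma>0\}$ in $\E$ are metric products ${\bf X}\times F$ from the list
\[\widetilde{\bf AdS}^3\times\Sp^{m-1},\qquad \Hy^{n-1}\times\R,\qquad {\bf dS}^{n-1}\times\R,\qquad {\bf Min}^n\times\{\mathrm{pt}\}.\]
A \emph{region} is a component of $\delta^{-1}\{\sigma>0\}$.

\begin{lemma}\label{convex}
The map $\delta$ sends each region $N$ diffeomorphically onto $N_0\times F$, where $N_0\subseteq{\bf X}$ is bounded by disjoint, complete, totally geodesic hypersurfaces. If ${\bf X}=\Hy^{n-1}$, then $N_0={\bf X}$.
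\end{lemma}

\begin{proof}
The Killing fields of $F$ extend to $\tM$, where $\Gamma$ permutes them through a compact group. They are therefore complete, so $N=N_0\times F$ with a local isometry $\delta:N_0\to{\bf X}$.

Fix $\eta>0$. There is $\epsilon>0$ such that, at every point of $\{\sigma>0\}$, the exponential in ${\bf X}$ of the $\epsilon$-ball of some orthonormal frame lies in the round $\eta$-ball of $\E$. For Minkowski space, take the standard frame. Otherwise write $y=\sigma gy_0$, with $y_0$ a fixed unit vector, $g\in O(V_0)$ and $\sigma\|g\|\le C|y|$, and push forward a fixed frame by $g$. Since $M$ is compact, each $z\in N_0$ is therefore the center of such an ellipsoid in $N_0$, of bounded diameter for a $\Gamma$-invariant Riemannian metric on $\tM$.

In the Riemannian case this gives completeness. In the Lorentzian case, at most one singular value of a Lorentz transformation is less than $1$. So in a projective chart of ${\bf X}$:
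\begin{quote}
$(\dagger)$ If $z_k$ diverges in $N_0$ and $\delta(z_k)$ converges, then $z_k$ is the center of a flat disc of codimension one and fixed radius, and these discs leave every compact set.
\end{quote}

Suppose a closed planar half-disc minus its center lifts. Then the center lifts too. If not, let $z_k$ tend to the center through the open half-disc. The disc in $(\dagger)$ contains a segment of fixed length which starts at $z_k$ and stays in the open half-disc. Its far endpoint subconverges in $N_0$, a contradiction.

Next suppose that a triangle lifts, except possibly for a compact subset of the interior of one side. Choose coordinates in which that side lies on the horizontal axis, with the triangle below it. Sweep across it with the sets $\{t_2\le s+\epsilon t_1^2\}$, for small $\epsilon$ and increasing $s$. A first point that failed to lift would be the center of a half-disc as above. Hence the whole triangle lifts. By the usual open and closed argument on segments, each component of the preimage of a convex ball maps injectively onto a convex set.

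At a boundary point of this convex set inside the ball, the limit of the discs in $(\dagger)$ is a disc contained in the boundary. So the set is locally a half-space. Complete $N_0$ for the pullback of a complete Riemannian metric on ${\bf X}$. The result is a manifold whose boundary components cover complete, totally geodesic hypersurfaces of ${\bf X}$. These are simply connected, as $n\ge5$, and they separate ${\bf X}$. Attaching the outer side of each gives a connected covering of ${\bf X}$, which must be ${\bf X}$ itself.
\end{proof}

The regions form a locally finite family, so the stabilizer $\Gamma_N$ acts cocompactly on $\overline N$. A component of $\{\sigma>0\}$ is locally connected at its boundary in $\E$. Hence $\delta$ maps $\overline N$ homeomorphically onto an open subset of the closure of that component.

\subsection{Cocompact actions on a sheet}

Let $\mathcal Q$ be the space of functions $c|x|^2+b\cdot x+d$ on $\R^m$.

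\begin{lemma}\label{sheet}
Let $Y$ be a translation of a patch, with unbounded flow on $M$. Let $R\subset\tM$ be flow-invariant, and mapped homeomorphically by $\delta$ onto a nonempty open subset of a sheet $\mathcal I$ of the patch. Suppose $\Gamma_R\le\Gamma$ acts cocompactly on $R$, with holonomy preserving $\mathcal I$. Then $\Gamma_R$ is virtually infinite cyclic.
\end{lemma}

\begin{proof}
Identify $R$ with its image, and $\Gamma_R$ with an infinite discrete group of similarities. The linear parts fix the vector $w$ of $Y$. A point of $\mathcal I$ is a null hyperplane $\langle\xi,\cdot\rangle=t$, and translation by $b$ adds $\langle\xi,b\rangle$ to $t$. The lines on which $\xi$ is constant are the \emph{generators}. We make two observations.

First, let $w$ be spacelike. The linear parts act isometrically on the hemispheres $\pm\langle\xi,w\rangle>0$, which are copies of $\Hy^m$. By cocompactness, the projection of $R$ contains a hyperbolic ball of fixed radius about each of its points there. So $R$ contains all the generators over one hemisphere.

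Second, call a nontrivial unipotent one-parameter group $u^t$ \emph{recurrent} if $\gamma_ku^{t_k}\to1$ for some $t_k\to\infty$ and $\gamma_k\in\Gamma_R$. Such a group has no fixed point in $R$, because $\Gamma_R$ acts freely and properly. It is not the flow of $Y$, by (F3). Suppose a subgroup of $\Gamma_R$ is a lattice in $T\times U$, with $T$ a torus and $U$ simply connected and nilpotent. Since nilflows are distal, every unipotent one-parameter subgroup of $U$ is recurrent. In particular, a connected unipotent subgroup of $U$ that preserves a generator meeting $R$ has dimension at most one.

\emph{Case 1: the linear parts have a finite orbit in $\Hy^{m+1}\cup\Sp^m$.} Then $\Gamma_R$ is virtually polycyclic. We may assume that its Zariski closure is connected and solvable, and fixes a point. If the point is interior, then by Bieberbach's theorem $\Gamma_R$ is virtually a lattice in $T\times U$, with $U$ a group of translations. So $\dim U\le1$, as required.

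Otherwise a generator is preserved. In coordinates on its complement, $\Gamma_R$ acts by
\[(x,v)\mapsto(\lambda Ax+b,\ \mu v+Q(x)),\qquad A\in O(m),\quad Q\in\mathcal Q .\]
Here $Y=f\partial_v$ with $f\in\mathcal Q$ of some degree $d$, and invariance of $Y$ gives $\mu=\lambda^d$.

Suppose $\lambda\equiv1$. A polycyclic discrete group whose eigenvalues all have modulus one is virtually nilpotent, so $\Gamma_R$ is virtually a lattice in $T\times U$ with $U$ unipotent. If $R$ meets the preserved generator, then $\dim U\le1$. If not, cocompactness forces $R$ to project onto $\R^m$, and $U$ to be transitive on $\R^m$. Then $f$ is constant, $R=\R^{m+1}$ and $\dim U=m+1$. The kernel of the action of $U$ on $\R^m$ is a central line, so it is the flow of $Y$. This is impossible.

Suppose some element has $\lambda\ne1$. We may take its hyperbolic part to be $(x,v)\mapsto(\lambda x,\lambda^dv)$, so that $f$ is homogeneous. The commutator subgroup is a lattice in a unipotent group $U'$, on which this map acts with determinant one. Let $U'$ induce a $j$-dimensional group of translations of $\R^m$; these have weight $\lambda$. The kernel is trivial or is spanned by a field $f'\partial_v$ of weight $\lambda^{d-\deg f'}$, with $f'$ homogeneous and invariant under those translations.

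If $j>0$, it follows that $j=1$, $d=0$, and $f'$ is linear. The translations span a line through the origin, which $\Gamma_R$ preserves. The set $R$ avoids the zeros of $f'\partial_v$, so it projects to a proper open subset of the sphere $\Sp^{m-2}$ of directions normal to this line. The action on that sphere is isometric, so by cocompactness the subset is also closed. This is impossible, as $m\ge3$.

Thus $j=0$, and $U'$ consists of fields $f'\partial_v$ with $f'$ homogeneous of degree $d$. No such field is recurrent: either it is a multiple of $Y$, or $d=1$ and it vanishes on a generator over each hemisphere. So $\Gamma_R$ is abelian. Its Zariski closure is virtually $T\times\R\times U$, with $U$ consisting of fields of the same form. If $\Gamma_R$ had rank at least two, its span in $\R\times U$ would contain a recurrent line of $U$. So it has rank one.

\emph{Case 2: there is no finite orbit.} Then $w$ is spacelike, and the linear parts form a nonelementary group of isometries of $\Hy^m$. We claim that $R$ misses the generators over its limit set.

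If not, there are three loxodromic elements $\gamma_i$, with distinct repelling points $\zeta_i^-$, such that $R$ meets the generators over their attracting points. Each $\gamma_i$ contracts this generator by a factor $e^{-\ell_i}$ toward a point $o_i\notin R$. For two indices, say $1$ and $2$, the set $R$ has points on the same side of $o_i$. For $\xi$ in a hemisphere and $t=O(e^{j\ell_i})$, the point $\gamma_i^j(\xi,t)$ approaches the attracting generator, at height
\[o_i+C_i\,te^{-j\ell_i}/|\langle\xi,\zeta_i^-\rangle|+o(1),\qquad C_i>0.\]
The ratio $\langle\xi,\zeta_1^-\rangle/\langle\xi,\zeta_2^-\rangle$ takes every positive value. So we can choose $\xi$, $t$ and $j_1,j_2\to\infty$ such that both $\gamma_1^{j_1}(\xi,t)$ and $\gamma_2^{j_2}(\xi,t)$ converge in $R$. This contradicts properness and proves the claim.

Now go to infinity along a generator over the hemisphere, and return to a compact part of $R$. By the claim, this produces infinitely many elements with bounded linear part. Let $\Hy^k$ be the minimal invariant subspace of $\Hy^m$. The action on $\Hy^k$ is Zariski dense, hence discrete by (F4), so its kernel is infinite. By Bieberbach's theorem and the second observation, this kernel determines a recurrent line of translations, normalized by $\Gamma_R$. The line is orthogonal to $\R^{k,1}$ and differs from $\R w$. It therefore fixes a generator over each hemisphere, a contradiction.
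\end{proof}

\begin{corollary}\label{patch}
Let $Y$ be as above. Let $N\subsetneq\tM$ be open and flow-invariant, mapped diffeomorphically onto a convex subset of the patch. Suppose that $\overline N$ maps homeomorphically onto an open subset of the closed patch, and that $\Gamma_N$ is cocompact on $\overline N$. Then either $\overline N$ is a whole closed patch and $\Gamma_N=1$, or $\Gamma_N$ is virtually $\Z$ and $\partial N$ is a connected subset of one sheet.
\end{corollary}

\begin{proof}
If $\overline N$ contains a vertex, then $\Gamma_N$ fixes it and is trivial. So $\overline N$ is compact, hence is the whole closed patch. Otherwise Lemma \ref{sheet} shows that $\Gamma_N$ is virtually $\Z$. The quotient of $\overline N$ by any infinite cyclic subgroup is then a compact manifold homotopy equivalent to a circle, and has connected boundary by duality. So $\partial N$ is connected.
\end{proof}

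\section{The flow is semisimple}\label{sec.ss}

\subsection{Holonomy preserving a subspace of signature $(2,2)$}

Let $V_0$ have signature $(2,2)$. The identity component $G_0$ of its stabilizer in $G$ is locally isomorphic to $\SL_2(\R)\times\SL_2(\R)\times\SO(m)$. The next proposition settles kind (b).

\begin{proposition}\label{split}
Suppose that $h(\Gamma)<G_0$ has abelian image in the second factor $\PSL_2(\R)$, and that the image of $\delta$ meets $\E(V_0)$. Then $M$ has type I.
\end{proposition}

\begin{proof}
The action of $\SO(m)$ lifts to $\tM$. The quotient is a $3$-manifold $\widetilde{\mathcal B}$ with nonempty boundary, and $\tM=\partial(\widetilde{\mathcal B}\times D^m)$. By Lemma \ref{convex}, the interior of $\widetilde{\mathcal B}$ is a domain in $\widetilde{\bf AdS}^3\cong\R^3$ bounded by disjoint planes. So it is contractible, and $h$ is discrete and faithful. Thus $\mathcal B=\widetilde{\mathcal B}/\Gamma$ is a compact, irreducible, aspherical $3$-manifold. Its boundary is Lorentzian, so $\chi(\mathcal B)=0$.

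If the image of $\Gamma$ in the first factor is elementary, then $\Gamma$ is virtually polycyclic of cohomological dimension at most two. It is then virtually $\Z$ or $\Z^2$. Otherwise that image is discrete by (F4). The kernel is central, and it is nontrivial because $\chi(\mathcal B)=0$.

In both cases a finite cover of $\mathcal B$ has fundamental group with nontrivial center. It is Seifert fibered by Waldhausen's theorem \cite{waldhausen}. So we may assume $\mathcal B=\Sp^1\times\Sigma$, with $\Sigma$ an orientable surface with boundary. Now $M$ is the boundary of a $D^m$-bundle over $\mathcal B$. A double cover of $\Sp^1$ kills $w_2$ and makes the bundle trivial. Finally, $\partial(\Sigma\times D^m)=\#_k(\Sp^1\times\Sp^m)$.
\end{proof}

\begin{corollary}\label{cyclic}
If $\Gamma$ is virtually $\Z$, then $M$ has type I.
\end{corollary}

\begin{proof}
Assume $\Gamma=\Z$. By (F2) we may perturb the holonomy of a generator so that its linear image is semisimple, with elliptic part of finite order. A power of it then lies in a conjugate of $G_0$. If the image of $\delta$ missed $\E(V_0)$, the proof above would give a closed aspherical $3$-manifold with cyclic fundamental group. So Proposition \ref{split} applies.
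\end{proof}

\subsection{Complex structures}

\begin{proposition}\label{elliptic}
If $Y$ is of kind (a), then $\delta$ is a diffeomorphism onto $\E$. Hence $\Gamma$ is virtually $\Z$.
\end{proposition}

\begin{proof}
Take $z_0$ over $\E(W)$, and $f_j=\gamma_j\varphi^{t_j}$ with $t_j\to\infty$ and $f_jz_0\to z_1$. The elements $h_j=h(\gamma_j)e^{t_jY}$ project to an unbounded sequence in $U(k,1)\times O(W^\perp)$. Pass to a subsequence. By the Cartan decomposition, there are $Y$-orbits $\Delta^\pm\subset\E(W)$, lying over complex null lines, such that $h_j$ sends compact sets disjoint from $\Delta^-$ toward $\Delta^+$. The same holds for $h_j^{-1}$ with the roles exchanged.

The orbits through a small transversal at $z_i$ form a tube $T_i$. It maps diffeomorphically onto the full preimage of a tubular neighborhood of a photon.

Suppose $\delta(z_0)\in\Delta^-$ and $\delta(z_1)\in\Delta^+$. For large $j$, the sets $T_0$ and $f_j^{-1}T_1$ share $z_0$, and their images cover $\E$. As $\E$ is simply connected, these images have connected intersection. So $\E$ lifts, and (F1) applies.

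Otherwise, after inverting if necessary, $\delta(z_0)\notin\Delta^-$ and $\delta(z_1)\in\Delta^+$. The sets $f_j^{-1}T_1$ contain a fixed neighborhood of $z_0$, and give a lift of $\E\setminus\Delta^-$. The complement of $\delta^{-1}(\Delta^-)$ is connected, so $\delta$ is injective by (F1). Its image is $\E$ or $\E\setminus\Delta^-$, by flow-invariance. In the second case $f_j$ converges on all of $\tM$ to a map onto a curve. Then the Jacobian of $\varphi^{t_j}$ tends to zero uniformly on $M$, which is absurd.
\end{proof}

\subsection{Homotheties}

\begin{proposition}\label{homothety}
If $Y$ is of kind (c), then $M$ has type I.
\end{proposition}

\begin{proof}
Apply Lemma \ref{convex} with $V_0=\ker Y$. In $\E$, a component $\Hy^{n-1}\times\R$ is bounded by two vertices, two \emph{faces} $\Sp^m\times\R$, and a sphere of zeros of $Y$ between the faces. The lines of each face are orbits. A component ${\bf dS}^{n-1}\times\R$ has four faces. Each face separates components of the two sorts, and has a vertex in its closure.

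If the closure of a region contains a vertex, then its stabilizer is trivial, and this closure is a whole closed component. The same then holds for its neighbors. So $\tM=\E$, and Corollary \ref{cyclic} applies. Assume from now on that there are no vertices.

By hypothesis there is a region $N\cong\Hy^{n-1}\times\R$ with nonempty boundary. By (F3), $\Gamma_N$ acts properly on $\Hy^{n-1}$. Let $\overline N$ meet a face in $R\times\R$, where $R\subseteq\Sp^m$ is open and nonempty. Follow an orbit in this face toward the vertex, and return to a compact part of $\overline N$. This shows that $\Gamma_N$ is not proper on $R$, so $R$ meets the limit set.

If $\Gamma_N$ were nonelementary, $R$ would contain the whole limit set. The attracting point of a loxodromic element gives a closed orbit in $M$. All nearby orbits in the face are asymptotic to it, so they are not closed. This contradicts the density of attracting points.

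So $\Gamma_N$ virtually fixes a limit point in $R$, and acts properly on the orbit over it. It is therefore virtually generated by one loxodromic or parabolic element $\gamma$. Being open and invariant, $R$ contains $\Sp^m\setminus\operatorname{Fix}\gamma$, and so is connected and dense.

It follows that each de Sitter region has at most four faces. Hence the stabilizers of adjacent regions are commensurable, and $\Gamma$ commensurates $\langle\gamma\rangle$. If $\gamma$ is loxodromic, then $h(\Gamma)$ preserves its axis. It lies virtually over $\SO(1,1)\times\SO(1,1)\times\SO(m)$, and Proposition \ref{split} applies.

If $\gamma$ is parabolic, the zeros of $Y$ in $\overline N$ form an open subset of $\R^m$ on which a cyclic group of isometries acts cocompactly. This set must be empty. As in Corollary \ref{patch}, $\partial N$ is then connected. So $\tM$ consists of one de Sitter region and at most four neighbors, and $\Gamma$ is virtually $\Z$.
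\end{proof}

\section{The flow is a timelike or spacelike translation}\label{sec.transl}

\begin{proposition}\label{translation}
If $Y$ is of kind (d), then $\Gamma$ is virtually $\Z$.
\end{proposition}

\begin{proof}
The holonomy fixes $p$ up to sign. By Lemma \ref{convex}, each region is a convex subset of a patch. It has nonempty boundary by hypothesis, so Corollary \ref{patch} applies to it. If one region is a whole closed patch, then its neighbors contain vertices and are also whole. In that case $\tM=\E$. Otherwise each region has connected boundary. Then there are exactly two regions, and their stabilizers are virtually $\Z$.
\end{proof}

\section{The flow is a lightlike translation}\label{sec.null}

Choose coordinates $(a,x,y)\in\R^2\times\R^m\times\R^2$ in which the quadratic form is $2a\cdot y+|x|^2$ and the flow is
\[\tau^t(a,x,y)=(a+t(y_2,-y_1),\,x,\,y).\]
Its fixed set is the photon $\Delta=\E(\{x=y=0\})$. The identity component of its centralizer in $G$ is $H=(\tSL(\R)\times\SO(m))\ltimes\mathrm{Heis}$. This group acts by $(x,y)\mapsto(Ax+By,gy)$, and $\tau$ is the center of $\mathrm{Heis}$. We assume $h(\Gamma)<H$. Let $\Gamma_1$ and $\bar\Gamma$ be the images of $\Gamma$ in $\tSL(\R)$ and $\PSL_2(\R)$.

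\begin{theorem}\label{null}
Suppose that the flow of $\tau$ on $M$ is unbounded. Then one of the following holds.
\begin{enumerate}
\item The flow has no zeros, $\bar\Gamma$ is abelian, and some metric in the conformal class is preserved by every conformal flow commuting with $\tau$.
\item The map $\delta$ is injective, and $M$ has type I or II.
\end{enumerate}
\end{theorem}

\subsection{The foliation}

The fibers of the \emph{level} $\theta=\arg y:\E\setminus\Delta\to\R$ form an $H$-invariant foliation. On a patch $y_2>0$, use the coordinates $(u,x,v)=(y_1,x,a_1)/y_2$, with origin $o$. The metric is $2\,du\,dv+dx^2$, the flow is that of $\partial_v$, and the leaves are $u=\text{const}$. The stabilizer of a leaf acts on it by
\[(x,v)\mapsto(\lambda Ax+b,\ v+Q(x)),\qquad Q\in\mathcal Q .\]
The stabilizer of $o$ in $\tSL(\R)$ consists of the maps
\begin{equation}\label{g}
g_{\lambda,e}(u,x,v)=\Big(\frac{\lambda^2u}{1+eu},\ \frac{\lambda x}{1+eu},\ v+\frac{e|x|^2}{2(1+eu)}\Big).
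\end{equation}

Let $M^\circ$ and $\tM^\circ$ be the complements of the zeros of the flow. The second is simply connected, and the flow acts properly on it. Each leaf of $\tM^\circ$ is a product $D\times\R$, with a local diffeomorphism $x:D\to\R^m$. Let $r\in(0,\infty]$ be the radius of the largest ball about a given point that lifts to $D$. The leaf is \emph{complete} if $r=\infty$.

The stabilizer of $o$ in $H$ retracts onto $\SO(m)$. So there is a smooth $\Gamma$-equivariant choice of $b_z\in H/\SO(m)$, for $z\in\tM^\circ$, with $b_z(o)=\delta(z)$. In coordinates on the leaf of $z$, the element $b_z$ is described by two data:
\begin{itemize}
\item a number $\rho(z)>0$, such that $b_z$ scales $x$ by $1/\rho(z)$;
\item a function $P_z\in\mathcal Q$, whose graph passes through $z$ and is the image of $\{v=0\}$.
\end{itemize}
Let $\beta(z)$ be the gradient of $P_z$ at $x(z)$, and $c(z)$ its coefficient of $|x|^2$. The leafwise metric $\rho^2dx^2+(dv-\beta\cdot dx)^2$ and the volume $\rho^n\,du\,dx\,dv$ descend to $M^\circ$. Curves with $dv=\beta\cdot dx$ are \emph{horizontal}.

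Over a compact subset of $M^\circ$, the product $\rho r$ is bounded below, and $|\partial_v\beta|\le C\rho$. Also $d\log\rho$ and $\rho^{-2}dc$ are bounded along the leaves.

\begin{lemma}\label{collar}
\begin{enumerate}
\item The two leaves of $\E\setminus\Delta$ whose orbits end at a given zero lift entirely.
\item There is a locally finite, $\Gamma$-invariant family of zeros $\zeta$, each with its own coordinates $(a,x,y)$, such that $\{y_1=-1,\ |y_2|<2,\ |x|>2\}$ lifts to a flow-invariant set $E_\zeta$. Moreover, every point of $\tM^\circ$ close enough to the zeros lies either in an open set of complete leaves, or in some $E_\zeta$ with $|x|\ge100$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put a zero $\zeta$ at $a=(1,0)$. After a diagonal change of coordinates, the box $\{a_1=1;\ |a_2|,|x|,|y_2|<1\}$ lifts around $\zeta$. In it, $y_1=-a_2y_2-|x|^2/2$. An orbit is given by a ray $\{t(x,y):t>0\}$, and meets the box in a connected set.

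If $|y_1|<|y_2|$, the orbit meets the box for small $t$, whatever $x$ is. So these leaves are complete. If $y_1=-1$, $|y_2|<2$ and $|x|>2$, it meets the box at $t=2/|x|^2$. This defines $E_\zeta$. Finally, a point of the $\epsilon$-box with $|y_1|\ge|y_2|$ satisfies $0<-y_1\le|x|^2$, so $|x|/|y_1|\ge1/\epsilon$. Take $\epsilon=1/100$, and cover the compact zero set of $M$ by finitely many such boxes.
\end{proof}

The next lemma describes what happens when $\beta$ varies little along a long orbit segment.

\begin{lemma}\label{balanced}
Let $|T_k|\to\infty$, and let $z_k$ and $\gamma_k\varphi^{T_k}z_k$ converge in $\tM^\circ$. Suppose that
\begin{equation}\label{bal}
|\beta(\varphi^{T_k}z_k)-\beta(z_k)|\le C\max\{\rho(z_k),\rho(\varphi^{T_k}z_k)\}.
\end{equation}
Then one of the two limits lies in the closure of a set $\Pi\subsetneq\tM$, which is a union of complete leaves and maps diffeomorphically onto a patch. The $\Gamma$-translates of $\Pi$ are disjoint or equal, and Corollary \ref{patch} applies to $\Pi$.
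\end{lemma}

\begin{proof}
Put $f_k=\gamma_k\varphi^{T_k}$. After inverting if necessary, the maximum is $\rho(z_k)$. Along a subsequence, the holonomy of $f_k$ is then $b_k'g_kb_k^{-1}$. Here $b_k$ and $b_k'$ converge and send $o$ to the images of $z_k$ and $f_kz_k$, while $g_k=g_{\lambda_k,e_k}$ with $\lambda_k\le1$. By (F3), $g_k\to\infty$.

Let $\ell(y)$ be the limit of $(e_ky_1+y_2)/\sqrt{e_k^2+1}$. On the patch $\{\ell>0\}$, whose closure contains $o$, the maps $g_k$ converge to a map onto the $v$-axis. The orbits near $\lim f_kz_k$ form an embedded tube. Pulling it back by $f_k$ lifts larger and larger compact subsets of the patch $(\lim b_k)\{\ell>0\}$. By \eqref{g}, all these lifts contain the short segment issuing from $z_k$ in the $u$-direction with $e_ku\ge0$. So they agree, and define $\Pi$.

The maps $f_k$ converge on $\Pi$ to a map onto a curve. Since $M$ has finite volume, $\Pi\ne\tM$. The derivatives of $\varphi^{T_k}$ are locally uniformly bounded on every translate of $\Pi$. A translate overlapping $\Pi$ without being equal to it would contain an entire leaf of $\{\ell=0\}$. But $g_k$ is not equicontinuous along the orbit $\{\ell=0,\ x=0\}$.

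So the translates are disjoint or equal. One that meets the middle of a chart fills a definite part of that chart. Hence they are locally finite, and the stabilizer of $\Pi$ is cocompact on $\overline\Pi$.
\end{proof}

Let $K_k\ni x(z_k)$ be a compact connected subset of the factor $D$ of the leaf of $z_k$. We say that the points $z_k$ \emph{control} $K_k$ if deck transformations move the graphs of $P_{z_k}$ over $K_k$ into a fixed compact subset of $\tM^\circ$. These graphs then have bounded area, and on them $\rho\asymp\rho(z_k)$ and $\beta=\nabla P_{z_k}+O(\rho)$.

Suppose that $z_k$ and $\varphi^{T_k}z_k$ both control $K_k$, with $T_k\to\infty$. Put
\[Q_k=P_{\varphi^{T_k}z_k}-P_{z_k}\in\mathcal Q,\qquad\text{so that}\quad Q_k(x(z_k))=T_k .\]
Since the flow is proper, $Q_k\to+\infty$ uniformly on $K_k$. If $Q_k$ has a critical point in $K_k$ for infinitely many $k$, then the points of the two graphs above it satisfy \eqref{bal}.

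We will combine this with an elementary estimate. If $Q\in\mathcal Q$ is positive and has no critical point on the ball $B(x,R)$, then
\begin{equation}\label{harnack}
|\nabla Q(x)|\le2Q(x)/R .
\end{equation}
Indeed, along the line of steepest descent $Q=Q(x)-bt+ct^2$. Absence of a minimum before $t=R$ gives $c\le b/2R$, and then positivity at $t=R$ gives the bound.

\subsection{The leaves develop injectively}

\begin{proposition}\label{inj}
The map $\delta$ is injective on every leaf of $\tM^\circ$.
\end{proposition}

\begin{proof}
Failure of injectivity persists in nearby leaves. So it suffices to treat almost every incomplete leaf. On such a leaf, $r$ is locally the distance to a closed set. Hence $r^2-|x|^2$ is locally concave, $|\nabla r|=1$ almost everywhere, and $\operatorname{div}\nabla r\le(m-1)/r$ as a measure.

We first cut off the zeros. Let $\kappa(z)$ be the supremum of $|x|$, measured in the coordinates of $\zeta$, over all $E_\zeta$ containing $z$; put $\kappa=0$ if there are none. Consider a point of $E_\zeta$ on an incomplete leaf, with $|x|\ge10$. Every boundary point of its maximal ball that fails to lift lies in $\{|x|\le2\}$. So on an incomplete leaf, the function $\kappa$ is locally Lipschitz where $15<\kappa<35$, and $\nabla\kappa\cdot\nabla r>0$ there almost everywhere.

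Let $\chi$ be the function of $\kappa$ equal to $1$ for $\kappa\le20$, to $0$ for $\kappa\ge30$, and linear in between. Put $\chi=0$ on complete leaves. Then $\chi$ is flow-invariant, and vanishes near the zeros by Lemma \ref{collar}. Thus
\[\mu=\chi\,r^{-n}\,du\,dx\,dv\]
is a finite invariant measure on $M$. The leafwise vector field
\[\chi\,r^{1-n}\rho^{-n}\big(\nabla r+(\beta\cdot\nabla r)\partial_v\big)\]
is well defined on $M$ and has bounded norm $\chi(\rho r)^{1-n}$. Integrate by parts along plaques, using a partition of unity. With $\omega=r\,\partial_v\beta\cdot\nabla r$, this gives
\begin{equation}\label{stokes}
0=\int_M\chi\operatorname{div}(r^{1-n}\nabla r)\,du\,dx\,dv+\int_Mr^{1-n}\nabla\chi\cdot\nabla r\,du\,dx\,dv+\int_M\omega\,d\mu .
\end{equation}
The first term is at most $(1-n+m-1)\mu(M)=-2\mu(M)$. The second is nonpositive.

We claim that the third is at most $2\mu(M)$. The function $\omega$ is integrable, since $|\omega|\le C\rho r$. By Poincar\'e recurrence, for almost every $z$ there are $T_k\to\infty$ such that $\varphi^{T_k}z\to z$ in $M$, and $\rho r$ converges to its value at $z$. These points control the ball of any radius $R<r(z)$.

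Suppose $Q_k$ has critical points in this ball infinitely often. By Lemma \ref{balanced}, the leaf of $z$ then borders an interval of complete leaves. Only countably many leaves do so. For the others, \eqref{harnack} gives
\[\frac1{T_k}\int_0^{T_k}\omega(\varphi^tz)\,dt=\frac{r\,\nabla Q_k\cdot\nabla r}{T_k}\le\frac{2r}{R}.\]
The claim follows from Birkhoff's theorem.

So all three estimates are equalities. By the second, almost every incomplete leaf has either $\kappa\ge30$ everywhere or $\kappa\le20$ everywhere.

In the first case, $D$ is a union of lifted exteriors of balls. Two such exteriors in $\R^m$ have connected, unbounded intersection, so $D$ embeds. In the second case, $\operatorname{div}\nabla r=(m-1)/r$. Then $r^2-|x|^2$ is concave and harmonic, hence affine, and so $r=|x-\xi|$ for some point $\xi$. Thus $D$ covers $\R^m\setminus\{\xi\}$, which is simply connected.
\end{proof}

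From now on we regard each $D$ as a domain in $\R^m$.

\subsection{Compact minimal sets}

Let $\Lambda\subset M^\circ$ be a compact minimal set of the foliation, with preimage $\widetilde\Lambda$.

\begin{lemma}\label{nocrit}
The set $\Lambda$ is not a compact leaf, and no sequence $z_k\in\widetilde\Lambda$ satisfies \eqref{bal} with $|T_k|\to\infty$.
\end{lemma}

\begin{proof}
By Proposition \ref{inj} and Lemma \ref{sheet}, a compact leaf would be the quotient of $D\times\R$ by a virtually cyclic group. This is impossible, because $D\times\R$ has one end.

If \eqref{bal} held, then $\Lambda$ would lie in the image of $\overline\Pi$, for some $\Pi$ as in Lemma \ref{balanced}. The stabilizer of $\Pi$ is trivial or virtually $\Z$. So its orbits on the closed interval of levels accumulate only at fixed levels. The leaves of $\overline\Pi$ at a fixed level project to closed leaves of $M^\circ$. Hence $\Lambda$ would contain a compact leaf.
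\end{proof}

\begin{lemma}\label{iso}
Either $\Lambda=M$ and the foliation has no holonomy, or there is $C$ such that
\begin{equation}\label{pi}
\int F\rho^{-s}\,d\mathrm{vol}\le C\int|dF|\,\rho^{-s}\,d\mathrm{vol}
\end{equation}
for all $s\in[0,m]$ and all compactly supported $F\ge0$ of bounded variation on a leaf of $\widetilde\Lambda$. Here the volume and the norm are those of the leafwise metric.
\end{lemma}

\begin{proof}
Suppose \eqref{pi} fails along a sequence $(F_k,s_k)$, with $s_k\to s$. Normalize the measures $F_k\rho^{-s_k}d\mathrm{vol}$, push them to $\Lambda$, and take a limit. The limit annihilates weighted divergences of leafwise vector fields. So in each foliation chart it has the form $\rho^{-s}d\mathrm{vol}\otimes\nu$, with $\nu$ a transverse measure whose support is the trace of $\Lambda$. By \eqref{g}, every holonomy map $f$ satisfies
\[\nu(fI)=\int_I|f'|^{-s/2}\,d\nu .\]

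Suppose a leaf of $\Lambda$ has a nontrivial holonomy germ. The germ is projective, and $\Lambda$ accumulates on the leaf from at least one side. On that side, the germ or its inverse moves points toward the leaf with derivative at most $1$. The iterates of a fundamental interval are then disjoint and have nondecreasing positive mass, which is impossible.

So the leaves of $\Lambda$ have trivial holonomy. By Sacksteder's theorem \cite{sacksteder}, a compact exceptional minimal set of a $C^2$ foliation of codimension one contains a leaf with nontrivial holonomy. Hence $\Lambda$ is open, and $\Lambda=M$.
\end{proof}

Assume \eqref{pi} for the rest of this subsection. Let $z_k$ and $\varphi^{T_k}z_k$ in $\widetilde\Lambda$ control the support of a Lipschitz function $\psi(x)\ge0$. Let $\Omega_k$ be the set between their graphs. For $\alpha\in[0,m]$ and $q=\max(\alpha,1)$, apply \eqref{pi} to $F=\psi^q1_{\Omega_k}$ with $s=m-\alpha$. Using H\"older's inequality when $\alpha>1$, we obtain
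\begin{equation}\label{slab}
\int_{\Omega_k}\psi^q\rho^\alpha\,dx\,dv\le C\int_{\Omega_k}|\nabla\psi|^q\rho^{\alpha-q}\,dx\,dv+O(1).
\end{equation}
The constant $C$ depends only on $\Lambda$. The error comes from the two graphs. It is bounded if $\alpha=m$, or if $\rho$ is bounded above and below at both endpoints.

\begin{lemma}\label{notcomplete}
For every ergodic $\varphi^1$-invariant probability measure on $\Lambda$, almost every leaf is incomplete.
\end{lemma}

\begin{proof}
Suppose instead that almost every leaf is complete. Consider the cocycle $f(t)=\log\rho(\varphi^tz)-\log\rho(z)$. If its mean were nonzero, then $\rho$ would decay exponentially in one time direction. Then $\beta$ would converge, contrary to Lemma \ref{nocrit}. So the mean is zero. By Atkinson's theorem \cite{atkinson}, almost every point of a set of positive measure returns to that set infinitely often with $|f|\le1$, in both time directions.

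Fix $R$. Choose a set $A$, of measure greater than $0.99$, whose points uniformly control the balls of radius $R/\rho$. Let $A'\subseteq A$ consist of the points for which every forward and backward orbit segment spends at least half its integer times in $A$. By the maximal inequality, $A'$ has measure greater than $0.9$.

We claim that there are arbitrarily long orbit segments $[t_1,t_2]$, with both endpoints in $A$, such that $f\ge\max(f(t_1),f(t_2))-1$ for at least $1/20$ of the integer times.

Take a typical segment of length $2N$. Let $t_1$ minimize $f$ among its visits to $A'$. On one side of $t_1$, say the right, there are at least $N/2$ such visits. Let $t_2$ be the first visit to $A$ after $t_1+2N$ with $f(t_2)\le f(t_1)+1$. If $t_2-t_1\le8N$, the visits just mentioned suffice. Otherwise the visits to $A$ between $t_1+2N$ and $t_2$ suffice. This proves the claim.

Take such a segment, of length $T$. Normalize $x$ so that the orbit lies over $0$ and the larger value of $\rho$ at the endpoints is $1$. For large $T$, the corresponding function $Q$ is positive on $B(0,R)$, and has no critical point there by Lemma \ref{nocrit}. So $Q\le4T$ on $B(0,R/2)$ by \eqref{harnack}.

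Let $\psi$ be the logarithmic cutoff equal to $1$ on $B(0,1)$ and to $0$ outside $B(0,R/2)$. Apply \eqref{slab} with $\alpha=m$. The right side is at most $CT(\log R)^{1-m}+O(1)$. Each time with $\rho\ge1/e$, except for boundedly many near the ends, contributes a leafwise ball of fixed radius to the left side. These balls have bounded overlap, so the left side is at least $T/C-O(1)$. This is a contradiction for large $R$.
\end{proof}

\begin{lemma}\label{hardy}
Let $z\in\widetilde\Lambda$ lie on an incomplete leaf. Suppose that $T_k\to\infty$, that $\rho(\varphi^{T_k}z)$ is bounded, and that the points $\varphi^{T_k}z$ eventually control each compact connected subset of $D$ containing $x(z)$. Then $D=\R^m\setminus\{\xi\}$ for some $\xi$, and $Q_k/T_k$ converges to a positive multiple of $|x-\xi|^2$.
\end{lemma}

\begin{proof}
By Lemma \ref{nocrit} and \eqref{harnack}, any subsequence of $Q_k/T_k$ subconverges to some $Q\in\mathcal Q$ that is positive on $D$ and equals $1$ at $x(z)$. Divide \eqref{slab} by $T_k$, and use the lower bound on $\rho r$. This gives the Hardy inequalities
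\begin{equation}\label{hd}
\int_D\psi^qr^{-\alpha}Q\,dx\le C\int_D|\nabla\psi|^qr^{q-\alpha}Q\,dx,\qquad0\le\alpha\le m,
\end{equation}
for all $\psi\ge0$ compactly supported in $D$.

Let $(I_\alpha)$ be the statement that $r^{-\alpha}Q$ is integrable on bounded subsets of $D$. Clearly $(I_0)$ holds. Assume $(I_\alpha)$, with $\alpha\le m$. Take
\[\psi=\psi_0\max(r,\eta)^{-\epsilon},\]
where $\psi_0$ has compact support in $\R^m$. This function is admissible in \eqref{hd}: cutting it off in the layer $t<r<2t$ produces an error that tends to $0$ with $t$, by $(I_\alpha)$.

The derivative of the second factor contributes at most $C\epsilon^q$ times the left side. For a fixed small $\epsilon$ this term can be absorbed. The derivative of $\psi_0$ contributes a quantity bounded independently of $\eta$. Letting $\eta\to0$ gives $(I_{\alpha+\epsilon})$. After finitely many steps we reach $(I_m)$.

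Hence $Q$ vanishes at every point of $\partial D$ touched by a ball in $D$. These points are dense in $\partial D$, so $D$ is a component of $\{Q>0\}$. The zero set of $Q$ is a point, a sphere or a hyperplane. In the last two cases $Q\asymp r$ near it, which contradicts $(I_m)$. So it is a point, and this determines $Q$.
\end{proof}

\begin{proposition}\label{minimal}
Under \eqref{pi}, the product $\rho r$ is bounded on $\Lambda$, and each $D$ in $\widetilde\Lambda$ is the complement of a point. Also $c(\varphi^Tz)\to\pm\infty$ as $T\to\pm\infty$. Moreover $\Lambda=M$.
\end{proposition}

\begin{proof}
Take an ergodic measure for $\varphi^1$ on $\Lambda$, and lift it to the bundle of orthonormal frames in the $x$-directions. By Lemma \ref{notcomplete} and Poincar\'e recurrence, some $z$ on an incomplete leaf returns to itself together with its frame and its value of $\rho r$. The corresponding similarities of $\R^m$ tend to the identity. Compact parts of the leaf lift to nearby leaves, so Lemma \ref{hardy} applies to $z$.

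By Lemma \ref{nocrit}, there is $T_0$ such that the vector $\beta(\varphi^Tw)-\beta(w)$ is nonzero for all $w\in\widetilde\Lambda$ and $T\ge T_0$. Consider the graph of $P_z$ over the sphere $|x-\xi|=1$. On it, with $T=Q_k(x)$, this vector equals $\nabla Q_k+O(1)$, and so has degree one. By homotopy it has degree one for $T=T_0$.

The same holds on the corresponding spheres in nearby leaves of $\widetilde\Lambda$. Their domains $D$ therefore cannot contain the enclosed ball. So $\rho r$ is bounded on an open subset of $\Lambda$. By minimality, every point of $\Lambda$ is within bounded leafwise distance of this subset. Hence $\rho r$ is bounded on $\Lambda$.

Now $\rho\asymp1/r$, so the horizontal lifts of a path in $D$ have bounded length. Lemma \ref{hardy} thus applies to every $z$ and every sequence $T_k\to\infty$, and symmetrically to $T_k\to-\infty$. This proves all but the last assertion.

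Suppose $\Lambda\ne M$. Then $\Lambda$ is exceptional. So there is a leaf $L$ of $\widetilde\Lambda$, at $u=0$, which is isolated from $\widetilde\Lambda$ on one side, say $u>0$. For a small fixed $\epsilon$ and $w\in L$, lift the segment $b_w(\{0<u<\epsilon\}\times\{0\}\times\{0\})$ at $w$. By \eqref{g}, it covers the levels $u>0$ with
\begin{equation}\label{levels}
\rho(w)^2u<\epsilon\,(1-2c(w)u).
\end{equation}

Fix a small $u_1>0$. From a base point of $L$, move horizontally away from $\xi$ along a ray. On this path $\rho\to0$ and $c$ stays bounded. Stop somewhere, and follow the flow until $c$ first equals $1/2u_1$. Call the endpoint $z$.

Suppose a level satisfies \eqref{levels} at $z$, with $\epsilon/C$ in place of $\epsilon$. Then it satisfies \eqref{levels} all along the path. So the corresponding segment at $z$ meets the same leaves as the segment at the base point, and none of them is in $\widetilde\Lambda$.

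Take a sequence of such points $z$ with $\rho(z)\to0$, converging in $M$. Each has a one-sided transversal of definite length missing $\Lambda$, so they eventually lie on one plaque. This gives elements of $\Gamma$ that stabilize $L$. In the coordinate $1/u$, they act as affine maps with ratio far from $1$ and with fixed point arbitrarily close to $1/u_1$.

Two values of $u_1$ give noncommuting affine maps. Conjugating their commutator by powers of one of them gives arbitrarily small translations, all defined on one neighborhood of $u=0$. So $\Lambda$ has interior, a contradiction.
\end{proof}

\subsection{The global structure}

We now prove Theorem \ref{null}.

Suppose first that $\Lambda=M$ is minimal and without holonomy. By \cite{sacksteder,imanishi}, the leaf space of $\tM$ is then a line, on which $\Gamma$ acts through an abelian group. The level identifies this line with an interval $J$, in which all orbits are dense. So $\bar\Gamma$ is a nontrivial subgroup of a one-parameter group $e^{tS}$, and $S$ has no zero in $J$.

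The function $\sigma=|\det(y,Sy)|^{1/2}$ then defines a metric on $M$. A conformal field commuting with $\tau$ has $\mathfrak{sl}_2$-component proportional to $S$, so it preserves this metric. This is alternative (1).

In the remaining cases there are two possibilities.
\begin{itemize}
\item There are no zeros, and the conclusions of Proposition \ref{minimal} hold on $M$.
\item There are zeros. Then $M^\circ$ has no compact minimal set, so every leaf accumulates on the zeros.
\end{itemize}
In both cases each $D$ contains the exterior of a ball, locally uniformly in the leaf; in the second this is Lemma \ref{collar}.

Two nonseparated leaves would therefore contain distinct points with the same image. Nearby leaves would then contradict Proposition \ref{inj}. So the leaf space is Hausdorff, and the level identifies it with an interval $J$. Hence $\delta$ is injective, and
\[\tM^\circ=\big((J\times\R^m)\setminus\mathcal S\big)\times\R,\]
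where $\mathcal S$ is closed and projects properly to $J$. In particular $h$ is discrete and faithful.

The projection $\Gamma\to\Gamma_1$ is injective. If there are zeros, its kernel fixes them, and so is trivial. If there are none, its kernel fixes the puncture of every leaf, so it is bounded modulo $\tau$. It is then finite by (F3), hence trivial.

We identify $\Delta$ with the line of levels, by sending an orbit to its forward endpoint. Each component $I$ of the zero set in $\tM$ is an interval with cocompact cyclic stabilizer.

\medskip
\emph{The group $\bar\Gamma$ is elementary.} After passing to a finite cover, $\bar\Gamma$ fixes a point of $\Hy^2$ or of its boundary.

Suppose there are no zeros. If the fixed point is interior, then $\sigma=|y|$ is invariant. In that normalization $\rho$ is bounded, although $\rho\asymp1/r$. If the fixed point is on the boundary, then $J$ avoids its lifts, by minimality. So $\tM$ lies in a patch on which $\Gamma$ acts affinely, and $c/\rho^2$ descends to a bounded function on $M$. Both conclusions contradict Proposition \ref{minimal}.

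So there is a component $I$ of zeros. If $I=\Delta$, then $\tM=\E$ by Lemma \ref{collar} (1). Otherwise the generator $\gamma$ of its stabilizer is hyperbolic or parabolic, and $\bar\Gamma$ fixes an endpoint of $I$. The kernel of the translation number $\Gamma\to\Z$ fixes this endpoint, hence preserves $I$. Therefore $\Gamma$ is virtually $\Z$ or $\Z^2$. Corollary \ref{cyclic} handles $\Z$, so assume $\Gamma=\Z^2$. Then $J=\R$.

If $\gamma$ were parabolic, the leaves with levels in $I$ would form a patch, by Lemma \ref{collar} (1). Its translates would be disjoint or equal, its stabilizer would be $\langle\gamma\rangle$, and its boundary would meet both sheets. This contradicts Corollary \ref{patch}.

So $\gamma$ is hyperbolic. The centralizer in $H$ of the hyperbolic part of $h(\gamma)$ is virtually conjugate into $G_0$, with $V_0=\{x=0\}$. Thus $M$ has type I by Proposition \ref{split}.

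\medskip
\emph{The group $\bar\Gamma$ is nonelementary.} Now $J=\R$, and $\bar\Gamma$ is discrete by (F4). We may assume it is torsion-free. Let $\mathcal L\subseteq\R$ be the preimage of its limit set.

The commutator of two hyperbolic elements with disjoint axes is hyperbolic and has fixed points in $\R$. Using its conjugates, one sees that every nonempty closed $\Gamma_1$-invariant subset of $\R$ contains $\mathcal L$.

The set $\mathcal S$ is nonempty. Otherwise such a hyperbolic element would preserve an orbit in $\tM^\circ$. Along this orbit $\rho$ varies exponentially, so \eqref{bal} holds. Lemma \ref{balanced} would give an interval of levels whose translates are disjoint or equal. Its endpoints would have discrete orbits, which is impossible.

By compactness and Lemma \ref{collar}, each point of $\tM^\circ$ has a translate whose level lies in a fixed compact set, and at which $r$ is bounded below in the normalization $|y|=1$. Apply this to points approaching $\mathcal S$ at the level of a unit vector $y$. We obtain $\gamma_k\in\Gamma$ with $|\gamma_ky|\to0$, and with the levels of $\gamma_ky$ bounded. This has two consequences.
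\begin{itemize}
\item The level is a horospherical limit point. So $\mathcal S$ projects exactly onto $\mathcal L$. Also $\bar\Gamma$ has no parabolic elements, hence is convex cocompact.
\item The diameter of the slice of $\mathcal S$ is an invariant function of $y$, homogeneous of degree one, and locally bounded. So it vanishes.
\end{itemize}
Thus $\mathcal S$ is the graph of a continuous function $\xi$ on $\mathcal L$. At a level fixed by a hyperbolic element, $\xi$ is the fixed point of the induced similarity. Such levels are dense in $\mathcal L$, so $\tM^\circ$ \emph{is determined by $h$}. By properness, the zeros in $\tM$ form a union of components of $\Delta\setminus\mathcal L$.

Next we show that $\Gamma_1$ meets the center of $\tSL(\R)$ nontrivially. Otherwise $\Gamma\cong\bar\Gamma$ is a surface group or a free group.

In the first case $\tM\simeq\Sp^{m-1}$, so $H_n(M;\Z/2)=0$. In the second, compactify $\E$ to $\Sp^n$ by adding its two ends. The orbits over $\mathcal S$ join up into lines between these ends, and each component of $\Delta\setminus\tM$ meets one of them. So $\Sp^n\setminus\tM$ is connected. By Alexander duality $H_{n-1}(\tM;\Z/2)=0$, and again $H_n(M;\Z/2)=0$. Both cases are absurd.

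Let $h_0$ be the projection of $h$ to $\tSL(\R)\times\SO(m)$. The quotient $\E/\SO(m)$ is the closure of $\widetilde{\bf AdS}^3=\tSL(\R)$. It fibers equivariantly in lines over the closed disc $\overline{\Hy^2}$. Remove the fibers over the limit set. The quotient by $\Gamma_1$ is a circle bundle $\mathcal B$ over a compact surface. So $h_0$ is the holonomy of a closed manifold $M_0$, the boundary of a $D^m$-bundle over $\mathcal B$. Its developing image contains $\Delta\setminus\mathcal L$.

Conjugating $h$ by $(a,x,y)\mapsto(ta,x,y/t)$ gives representations $h_t$ that tend to $h_0$ as $t\to0$. By (F2), for small $t$ there is a structure $M_t$ on $M_0$ with holonomy $h_t$. There are finitely many orbits of components of $\Delta\setminus\mathcal L$, so we may assume that its developing image meets each component.

The flow of $\tau$ on $M_t$ is unbounded, because $\Gamma_1$ is discrete. So everything proved above applies to $M_t$. After conjugating back, we find $\tM\subseteq\tM_t$. Then $M$ is a compact open subset of $M_t$, and so $M=M_t$ is diffeomorphic to $M_0$.

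If $\partial\mathcal B\ne\emptyset$, then $M$ has type I, as in Proposition \ref{split}. Otherwise $\mathcal B=\Gamma_1\backslash\tSL(\R)$. By the Gysin sequence, $w_2$ of the bundle vanishes on a finite cover of $\mathcal B$. The bundle is trivial there, so $M$ has type II. This proves Theorem \ref{null}. \qed

\section{End of the classification, and examples}\label{sec.examples}

\subsection{Proof of Theorem \ref{main}}

Let $X$ be essential, and take $Y$ from Proposition \ref{reduction}. In kinds (a) to (d), $M$ has type I by Propositions \ref{elliptic}, \ref{split}, \ref{homothety} and \ref{translation}, together with Corollary \ref{cyclic}. In kind (e), alternative (1) of Theorem \ref{null} would make $X$ inessential. So alternative (2) holds.

For the converse, form $M_0$ as above, with trivial $\SO(m)$-component, from a convex cocompact free Fuchsian group of any rank $k\ge0$. This is essentially the construction of \cite{frances}, and it gives the manifolds in (I). The generator of $\tau$ has zeros at which its first jet vanishes, so it is essential. Type II is realized in the next subsection.

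\subsection{Proof of Theorem \ref{examples} (1)}

Lift a cocompact surface group to $\SL_2(\R)$, and let $\Gamma$ be its preimage in $\tSL(\R)$. It has a presentation with a central generator $\zeta$ and one further relation $\prod[\alpha_i,\beta_i]=\zeta^e$, where $e\ne0$. Every cocompact lattice is commensurable with such a group.

The first cohomology of the surface group with coefficients in $\operatorname{Hom}(\R^2,\R^m)$ is nonzero, by its Euler characteristic. Choose a cocycle $B$ that is not a coboundary. Lift the maps $(x,y)\mapsto(x+B_\gamma y,\gamma y)$, for the generators $\alpha_i$ and $\beta_i$, to $H$. The product of commutators equals $\zeta^e\tau^t$ for some $t$. Setting $h(\zeta)=\zeta\tau^{t/e}$ defines a representation of $\Gamma$.

A conjugate of $h$ is close to $h_0$. By (F2) it is the holonomy of a structure on $(\Gamma\backslash\tSL(\R))\times\Sp^{m-1}$. By Section \ref{sec.null}, its developing image is $\{y\ne0,\ x\ne\xi(y)\}$. Here $\xi:\R^2\setminus\{0\}\to\R^m$ is continuous, homogeneous of degree one, and satisfies
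\[\xi(\gamma y)=\xi(y)+B_\gamma y .\]
The function $|x-\xi(y)|$ defines a continuous invariant metric.

A smooth invariant metric would be given by a smooth, positive, $\Gamma$-invariant function $\sigma(x,y)$, homogeneous of degree one. The group $\Gamma$ has dense orbits in $\R^2\setminus\{0\}$ by \cite{hedlund}. So $\sigma=\Phi(x-\xi(y))$ for a positive homogeneous function $\Phi$, smooth away from $0$. The gradients of $\Phi$ span $\R^m$, so $\xi$ is smooth by the inverse function theorem.

The Hessian of $\xi$ is then $\Gamma$-invariant. It has the form $k(y)\det(y,\cdot)^2$, with $k$ invariant and homogeneous of degree $-3$. By density of orbits, $k=0$. So $\xi$ is linear and $B$ is a coboundary, a contradiction. The flow is therefore essential, and it remains so on finite covers. \qed

\subsection{Proof of Theorem \ref{examples} (2)}

Take $m=2$ in the coordinates of Section \ref{sec.null}. Consider the transformations
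\[(a_i,x_i)\mapsto(a_i-tx_i-t^2y_i/2,\ x_i+ty_i),\qquad i=1,2,\]
together with the diagonal subgroup of $\SL_2(\R)$. They generate a copy of $\mathrm{Sol}$ that commutes with $\tau$. This group preserves the signs of $y_1$ and $y_2$, and the map
\[F=(2y_1y_2,\ -2a_1y_1-x_1^2).\]

Consider the closed curve of null rays
\[y=(\cos\theta,\sin\theta),\qquad x=(\sin\theta,\cos\theta),\qquad a=-y/2 .\]
Along it $F=(\sin2\theta,\cos2\theta)$. So the curve is transverse to the orbits of $\mathrm{Sol}$, and meets each at most once. The formulas show that the stabilizer of each of its points is trivial. Hence $\mathrm{Sol}\times\Sp^1$ embeds equivariantly as an open set of null rays, and $(\Gamma\backslash\mathrm{Sol})\times\Sp^1$ is conformally flat.

The flow of $\tau$ descends to this manifold. It acts on $F$ by $(F_1,F_2)\mapsto(F_1,F_2-tF_1)$. The induced flow on $\Sp^1$ has four fixed points, with wandering intervals between them. So the flow preserves no volume, and it is essential. \qed

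\end{document}
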